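\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\supp}{supp}

\newcommand{\rarrow}{\longrightarrow}
\newcommand{\ot}{\otimes}
\newcommand{\bu}{\bullet}
\newcommand{\boC}{\mathbb C}
\newcommand{\boQ}{\mathbb Q}
\newcommand{\boZ}{\mathbb Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\HF}{\mathbf H\mathfrak F}
\newcommand{\LHF}{\mathbf{LH}\mathfrak F}
\newcommand{\cF}{\mathcal F}

\newcommand{\Section}[1]{\bigskip\section{#1}\medskip}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exs}[thm]{Examples}

\begin{document}

\title[Uncountable groups and Kropholler's hierarchy]
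{Uncountable groups, Kropholler's hierarchy, \\ and Holt's conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We show that a solvable group belongs to Kropholler's class $\HF$ if
and only if its cardinality does not exceed~$\aleph_\omega$.
 In particular, the free abelian group of rank~$\aleph_{\omega+1}$ is not
in $\HF$, so $\HF$ differs from its local closure $\LHF$.
 The proof uses a change of rings which turns the trivial module into
a $\kappa$-flat module.
 We also show that an amenable group of cardinality at least~$\aleph_n$
has cohomological dimension at least $n+1$ over every field, and deduce
Holt's conjectures on the cohomological dimension and the top
cohomology of locally finite groups.
 No axioms beyond ZFC are used.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
\medskip

\subsection{{}}
 A group is \emph{hierarchically decomposable} if it can be taken apart
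into finite groups by repeated actions on finite-dimensional
contractible complexes.
 More precisely, let us call a class of groups \emph{$\bH$-closed} if it
contains every group $G$ for which there is a finite-dimensional
contractible $G$-complex with all the cell stabilizers in this class.
 Then $\HF$ is the smallest $\bH$-closed class containing the finite
groups, and $\LHF$ is the class of groups whose finitely generated
subgroups belong to~$\HF$.

 Both classes were introduced by Kropholler~\cite{Kro}, who proved that
a torsion-free group of type $FP_\infty$ in $\LHF$ has finite
cohomological dimension.
 They have since become a standard setting for theorems on the cohomology
of infinite groups.
 The class $\LHF$ contains all solvable groups and all linear groups.
 The class $\HF$ is filtered by subclasses $\bH_\alpha\mathfrak F$
indexed by the ordinals; the first nontrivial one, $\bH_1\mathfrak F$,
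consists of the groups acting on a finite-dimensional contractible
complex with finite stabilizers.

\subsection{{}}
 Is $\LHF$ actually larger than~$\HF$?
 The familiar groups outside of $\HF$, such as Thompson's
group~$F$~\cite{Kro} or the groups with fixed point properties
constructed in~\cite{ABJ}, are finitely generated, so they do not belong
to $\LHF$ either.
 The theorem of Januszkiewicz, Kropholler, and Leary~\cite{JKL} that
the filtration does not stop at any countable ordinal does not separate
the two classes.
 In fact, they contain the same groups of cardinality at
most~$\aleph_\omega$.

 Free abelian groups are the natural test case.
 Dicks, Kropholler, Leary, and Thomas~\cite{DKLT} located those of rank
up to~$\aleph_\omega$ in the hierarchy.
 The rank $\aleph_{\omega+1}$ was left open, and with it the question
whether $\HF=\LHF$.
 To the best of our knowledge, both questions have remained open since.

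\subsection{{}}
 The main result of this paper answers them:
\emph{a solvable group belongs to\/ $\HF$ if and only if its cardinality
is at most\/~$\aleph_\omega$} (Theorem~\ref{main-thm}).
 Hence $\HF\ne\LHF$.
 One consequence is that the additive group of real numbers is
hierarchically decomposable if and only if
$2^{\aleph_0}<\aleph_\omega$.

 The reason is a sharp bound for the size of stabilizers
(Theorem~\ref{stabilizer-thm}).
 Let $\kappa\ge\aleph_n$ be an uncountable regular cardinal.
 Then \emph{any action of a solvable group of cardinality~$\kappa$ on
a rationally acyclic complex of dimension at most~$n$ has a stabilizer
of cardinality~$\kappa$}.

\subsection{{}}
 The difficulty with $\kappa=\aleph_{\omega+1}$ is that the stabilizers
to be excluded may have cardinality~$\aleph_\omega$ and infinite
cohomological dimension.
 So nothing is learned by comparing their dimensions with that of
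the group.
 Only their size is available.

 We use an idea from Positselski's paper~\cite{Pper}, where it serves
to embed abelian categories into module categories with the Ext groups
preserved.
 There one passes to a large ring, over which the objects of interest
become \emph{$\kappa$-flat} modules, that is, $\kappa$-filtered colimits
of projective ones.
 Modules presented by less than~$\kappa$ generators and relations cannot
tell a projective resolution of a $\kappa$-flat module from a split
exact complex.

 In our setting, the large ring is the product $\boC^\kappa$, and
the group maps to it by a suitable family of characters.
 The trivial module becomes $\kappa$-flat, while the permutation modules
with small stabilizers become direct sums of $\kappa$-presentable
modules.
 An action in dimension~$n$ then bounds the projective dimension of
this $\kappa$-flat module by~$n$, whatever the dimensions of
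the stabilizers may be.
 An induction of the kind introduced by Osofsky~\cite{Oso} shows that
the projective dimension is larger.

\subsection{{}}
 A second problem about uncountable groups studied in~\cite{DKLT} goes
back to Holt~\cite{Holt}.
 Let $G$ be a locally finite group of cardinality~$\aleph_n$, and let
$k$~be a finite field whose characteristic is not the order of
an element of~$G$.
 Holt conjectured that
\begin{enumerate}
\item[(i)] the cohomological dimension $\cd_kG$ is equal to $n+1$;
\item[(ii)] the group $H^{n+1}(G,kG)$ has cardinality $2^{\aleph_n}$;
\item[(iii)] $H^i(G,kG)=0$ for $0\le i\le n$.
\end{enumerate}
 Kropholler and Thomas~\cite{KT} obtained consistency results, which
depend on additional set-theoretic hypotheses.
 Unconditional results in low degrees and for special classes of groups
can be found in~\cite{Holt,DKLT}.

 We prove (i) and~(ii) in ZFC, for all~$n$ and all~$G$.
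 The lower bound in~(i) turns out to need only amenability:
\emph{any amenable group of cardinality at least\/~$\aleph_n$ has
cohomological dimension at least $n+1$ over every field}
(Theorem~\ref{amenable-thm}).
 The proof performs the $n$ steps of Osofsky's induction simultaneously,
and uses an invariant measure in place of commutativity.

 We do not prove~(iii).
 Nor do we know whether ``solvable'' can be replaced by ``locally
finite'' in the main result.

\subsection{{}}
 The paper is arranged as follows.
 Section~\ref{flat-secn} contains an upper and a lower bound for
the projective dimension of $\kappa$-flat modules.
 The change of rings is constructed in Section~\ref{stabilizers-secn},
where the two bounds are played against each other.
 The main result is deduced in Section~\ref{hierarchy-secn}.
 Amenable groups and the conjecture~(i) are treated in
Section~\ref{amenable-secn}, and the conjecture~(ii) in
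Section~\ref{top-secn}.
 In the last Section~\ref{examples-secn} we list some consequences,
together with examples showing that our assumptions are needed.

\subsection{{}}
 Let us fix the terminology.
 A module is \emph{$\kappa$-presentable} if it has a presentation with
less than~$\kappa$ generators and less than~$\kappa$ relations.
 Modules are left modules unless stated otherwise, and complexes of
modules are graded homologically.
 A \emph{$G$-complex} is a CW-complex on which $G$ acts by permuting
the cells, the stabilizer of each cell fixing it pointwise.
 A CW-complex is \emph{rationally acyclic} if it has the rational
homology of a point.
 A \emph{club} is a closed unbounded subset of an uncountable regular
cardinal, and a subset is \emph{stationary} if it meets every club.
 The letter~$n$ always denotes a nonnegative integer.

\Section{Projective Dimension of $\kappa$-Flat Modules}
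\label{flat-secn}

 Let $R$ be an associative ring and $\kappa$~be a regular cardinal.
 An $R$-module is called \emph{$\kappa$-flat} if it is the colimit of
a $\kappa$-filtered diagram of projective modules.
 We need two properties of such modules.

\begin{thm}[{\cite[Theorem~6.1 and Lemma~6.2(a)]{Pper}}]
\label{quoted-thm}
\textup{(a)} Any morphism from a $\kappa$-presentable module to
a $\kappa$-flat module factors through a projective module. \par
\textup{(b)} The kernel of a surjective morphism between $\kappa$-flat
modules is $\kappa$-flat.
\end{thm}

 They provide the following upper bound.
 Notice that nothing is assumed about the projective dimensions of
the modules~$C_i$.

\begin{prop} \label{upper-bound-prop}
 Let $F$ be a $\kappa$-flat $R$-module, and let $C_\bu$ be a complex
concentrated in the degrees $0,\dotsc,n$ whose terms are direct sums of
$\kappa$-presentable $R$-modules.
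 Suppose that a morphism of complexes $\epsilon\colon C_\bu\rarrow F$ has
a right inverse in the derived category of $R$-modules.
 Then\/ $\pd_RF\le n$.
\end{prop}

\begin{proof}
 Choose a projective resolution $Q_\bu\rarrow F$, with the syzygy modules
$F_0=F$ and $F_{i+1}=\ker(Q_i\to F_i)$.
 All the modules $F_i$ are $\kappa$-flat by Theorem~\ref{quoted-thm}(b).
 By Theorem~\ref{quoted-thm}(a), any morphism from
a $\kappa$-presentable module to $F_i$ lifts to~$Q_i$.
 The same is then true for any morphism $C_i\rarrow F_i$.
 So one can lift~$\epsilon$, degree by degree, to a morphism of complexes
$C_\bu\rarrow Q_\bu$.

 This morphism lands in the subcomplex
$Q_{\le n}=(Q_n\to\dotsb\to Q_0)$.
 Therefore, $F$ is a retract of $Q_{\le n}$ in the derived category.
 For any module $M$, there are no nonzero morphisms
$Q_{\le n}\rarrow M[n+1]$ in the derived category.
 Hence $\Ext_R^{n+1}(F,M)=0$.
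\end{proof}

 For the lower bounds, we express projectivity by an equation which can
be inherited by quotient complexes.

\begin{lem} \label{equation-lem}
 Let $\partial\colon P_{n+1}\rarrow P_n$ be a morphism of projective
modules.
 Its cokernel is projective if and only if there is a morphism
$s\colon P_n\rarrow P_{n+1}$ such that $\partial s\partial=\partial$.
 In particular, if $P_\bu$ is a projective resolution of a module $M$,
then such a morphism~$s$ exists if and only if\/ $\pd_RM\le n$.
\end{lem}

\begin{proof}
 If $s$~exists, then $\partial s$ is a projection of $P_n$ onto
the image of~$\partial$, so the cokernel is a direct summand of~$P_n$.
 If the cokernel is projective, then the image of~$\partial$ is a direct
summand of $P_n$, hence a projective module.
 Take~$s$ to be a projection onto the image followed by a section
of~$\partial$.
 In the case of a resolution, the cokernel is the $n$-th syzygy of~$M$.
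\end{proof}

 The next proposition is a variant of theorems of Osofsky~\cite{Oso}
and Mitchell~\cite{Mit}, and the proof follows their method.

\begin{prop} \label{lower-bound-prop}
 Let $R$ be a commutative ring and $\kappa\ge\aleph_n$ be a regular
cardinal.
 Let $(e_\alpha)_{\alpha<\kappa}$ be idempotents in $R$ such that
$Re_\alpha\varsubsetneq Re_\beta$ for $\alpha<\beta$, and put
$I=\bigcup_{\alpha<\kappa}Re_\alpha$.
 Then the $R$-module $R/I$ is $\kappa$-flat and\/ $\pd_RR/I>n$.
\end{prop}

\begin{proof}
 The module $R/I$ is the colimit of the chain of projective modules
$R/Re_\alpha$, so it is $\kappa$-flat.
 We prove the inequality by induction on~$n$.
 The ideal $I$ is not finitely generated, so $R/I$ is not projective.
 This is the case $n=0$.

 Let $n\ge1$, and suppose that $\pd_RR/I\le n$; then $\pd_RI\le n-1$.
 For $\gamma\le\kappa$, put $I_\gamma=\sum_{\alpha<\gamma}Re_\alpha$ and
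$$
 B_p(\gamma)=\bigoplus\nolimits_{\alpha_0<\dotsb<\alpha_p<\gamma}
 Re_{\alpha_0},\qquad p\ge0.
$$
 The differential is the alternating sum of the maps omitting one index,
where the omission of~$\alpha_0$ acts by the inclusion
$Re_{\alpha_0}\subset Re_{\alpha_1}$.
 Then $B_\bu(\gamma)$ is a projective resolution of~$I_\gamma$.
 Indeed, for $\gamma=\beta+1$ the augmented complex is contracted by
appending the index~$\beta$, and for limit ordinals one passes to
the union.
 The terms of $B_\bu(\gamma)$ are direct summands of those of
$B_\bu(\kappa)$, so $B_\bu(\kappa)/B_\bu(\gamma)$ is a projective
resolution of $I/I_\gamma$.

 Lemma~\ref{equation-lem} provides a morphism
$s\colon B_{n-1}(\kappa)\rarrow B_n(\kappa)$ with
$\partial s\partial=\partial$.
 The image under~$s$ of each of the cyclic summands involves only
finitely many indices.
 Therefore, the ordinals $\gamma<\kappa$ for which
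$s(B_{n-1}(\gamma))\subset B_n(\gamma)$ form a club.
 As $\aleph_{n-1}<\kappa$, this club contains an ordinal~$\gamma$ of
cofinality~$\aleph_{n-1}$.
 The morphism~$s$ descends to $B_\bu(\kappa)/B_\bu(\gamma)$, and
we obtain $\pd_RI/I_\gamma\le n-1$.

 Now $Re_\gamma/I_\gamma=e_\gamma(I/I_\gamma)$ is a direct summand of
$I/I_\gamma$.
 So the module
$$
 R/I_\gamma\simeq Re_\gamma/I_\gamma\oplus R(1-e_\gamma)
$$
has projective dimension at most $n-1$.
 This contradicts the induction assumption, applied to a cofinal
subchain of $(e_\alpha)_{\alpha<\gamma}$ of order type~$\omega_{n-1}$.
\end{proof}

\Section{Stabilizers in Actions of Large Solvable Groups}
\label{stabilizers-secn}

 In this section, $\kappa$~is an uncountable regular cardinal and
$R=\boC^\kappa$ is the ring of all functions $\kappa\rarrow\boC$.
 Let $e_\alpha\in R$ be the characteristic function of the set
$\{\delta\mid\delta\le\alpha\}$.
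 Put $I=\bigcup_{\alpha<\kappa}Re_\alpha$ and $F=R/I$.
 The following lemma realizes $F$ as a base change of the trivial
representation of a group.

\begin{lem} \label{change-of-rings-lem}
 Any solvable group of cardinality at least~$\kappa$ has a subgroup $G$
admitting a homomorphism of\/ $\boC$-algebras
$\theta\colon\boC G\rarrow R$ such that \par
\textup{(a)} the elements $\theta(g)-1$, \ $g\in G$, generate
the ideal~$I$; \par
\textup{(b)} viewing $I$ as a right\/ $\boC G$-module via~$\theta$, one
has\/ $\Tor_p^{\boC G}(I,\boC)=0$ for all $p\ge0$.
\end{lem}

\begin{proof}
 Choose a subgroup of cardinality exactly~$\kappa$, and let $\Gamma$ be
the last term of its derived series that has cardinality~$\kappa$.
 Then the commutator subgroup $N\subset\Gamma$ has cardinality less
than~$\kappa$, while the abelian group $\Gamma/N$ hascardinality~$\kappa$.

 Let $M$ be the disjoint union of the homology groups $H_q(N,\boZ)$, \
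$q\ge0$.
 The bar complex shows that $|M|\le|N|+\aleph_0<\kappa$.
 The group $\Gamma/N$ acts on $M$ by conjugation.
 The stabilizer of each element has index less than~$\kappa$, hence
cardinality~$\kappa$.
 Choose a sequence $(m_\alpha)_{\alpha<\kappa}$ in which every element of
$M$ occurs $\kappa$~times.
 By transfinite recursion, choose $t_\alpha\in\Gamma/N$ so that
$$
 t_\alpha m_\alpha=m_\alpha\quad\text{and}\quad
 t_\alpha\notin A_\alpha,\qquad\text{where }
 A_\alpha=\langle t_\beta\mid\beta<\alpha\rangle.
$$
 This is possible because $|A_\alpha|<\kappa$.
 Put $A=\bigcup_{\alpha<\kappa}A_\alpha$, and let $G\subset\Gamma$ be
the preimage of~$A$.

 For every $\delta<\kappa$, there is a character
$\chi_\delta\colon A\rarrow\boC^*$ such that
$$
 \chi_\delta(t_\alpha)=1\ \text{ for $\alpha<\delta$},\qquad
 \chi_\delta(t_\alpha)\ne1\ \text{ for $\alpha\ge\delta$}.
$$
 To construct it, start with the trivial character of $A_\delta$ and
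extend it along the chain.
 A character of $A_\alpha$ extends to $A_{\alpha+1}$, since $\boC^*$ is
divisible.
 If the extension takes~$t_\alpha$ to~$1$, multiply it by a nontrivial
character of the nontrivial cyclic group $A_{\alpha+1}/A_\alpha$.
 Define $\theta(a)=(\chi_\delta(a))_{\delta<\kappa}\in R$ for $a\in A$,
and pull this back to~$G$.

 Part~(a): the function $\theta(t_\alpha)-1$ is nonzero exactly at
the points $\delta\le\alpha$, so it generates the ideal $Re_\alpha$.
 It remains to recall that the elements~$t_\alpha$ generate~$A$.

 Part~(b): the groups in question are the homology groups $H_p(G,I)$.
 The subgroup $N$ acts trivially on the torsion-free abelian group~$I$.
 So the Lyndon--Hochschild--Serre spectral
sequence~\cite[Chapter~VII]{Bro} takes the form
$$
 E^2_{pq}=H_p(A,\,H_q(N,\boZ)\ot_\boZ I)\Longrightarrow H_{p+q}(G,I),
$$
with $A$ acting diagonally on the tensor product.
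 Let us show that $E^2_{pq}=0$.

 Homology commutes with directed colimits, and tensoring with
$Re_\alpha$ over~$\boZ$ is exact.
 A finitely generated $\boZ A$-submodule of $H_q(N,\boZ)$ has a finite
filtration with cyclic quotients.
 So it suffices to check that $H_p(A,\,V\ot_\boZ Re_\alpha)=0$, where
$\alpha<\kappa$ and $V$ is a subquotient of $H_q(N,\boZ)$ generated by
the image of one element $m\in M$.

 Choose $\beta\ge\alpha$ with $m_\beta=m$.
 Then $t_\beta$ acts trivially on $V$, because $A$ is abelian.
 On the other hand, $t_\beta-1$ acts invertibly on $Re_\alpha$.
 Hence $t_\beta-1$ is an automorphism of the $\boZ A$-module
$V\ot_\boZ Re_\alpha$.
 It induces the zero map on the homology of $A$, since $t_\beta$ is
central.
 Therefore, the homology vanishes.
\end{proof}

\begin{thm} \label{stabilizer-thm}
 Let $\kappa\ge\aleph_n$ be an uncountable regular cardinal, $G$~be
a solvable group of cardinality at least~$\kappa$, and $X$ be
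a rationally acyclic $G$-complex of dimension at most~$n$.
 Then the stabilizer of some cell of $X$ has cardinality at
least~$\kappa$.
\end{thm}

\begin{proof}
 Suppose that all the stabilizers have cardinality less than~$\kappa$.
 Passing to a subgroup, we may assume that there is a homomorphism
$\theta\colon\boC G\rarrow R$ as in Lemma~\ref{change-of-rings-lem}.
 By part~(a) of the lemma, $R\ot_{\boC G}\boC=F$.
 So the augmentation of the cellular chain complex of $X$ induces
a morphism
$$
 \epsilon\colon C_\bu=R\ot_{\boC G}C_\bu(X,\boC)\rarrow F.
$$
 The complex $C_\bu$ is concentrated in the degrees $0,\dotsc,n$.
 Its terms are direct sums of the modules
$$
 R\ot_{\boC G}\boC[G/S]\simeq R/(\theta(g)-1\mid g\in S),
$$
where $S$ is a cell stabilizer.
 These modules are $\kappa$-presentable, as $|S|<\kappa$.

 We claim that $\epsilon$~has a right inverse in the derived category.
 Let $P_\bu\rarrow\boC$ be a free resolution over $\boC G$.
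 Since $X$ is rationally acyclic, there is a morphism
$P_\bu\rarrow C_\bu(X,\boC)$ compatible with the augmentations.
 Hence the composition
\begin{equation} \label{composition}
 R\ot_{\boC G}P_\bu\rarrow F\ot_{\boC G}P_\bu\rarrow F
\end{equation}
factors through~$\epsilon$.
 The first morphism in~\eqref{composition} is surjective with the kernel
$I\ot_{\boC G}P_\bu$, so it is a quasi-isomorphism by
Lemma~\ref{change-of-rings-lem}(b).
 The group $G$ acts trivially on $F$; therefore
$$
 F\ot_{\boC G}P_\bu\simeq F\ot_\boC(\boC\ot_{\boC G}P_\bu).
$$
 Any element of $\boC\ot_{\boC G}P_0$ of augmentation~$1$ is a cycle, and
it defines an $R$-linear section of the second morphism
in~\eqref{composition}.
 This proves the claim.

 By Proposition~\ref{lower-bound-prop}, the module $F$ is $\kappa$-flat
and $\pd_RF>n$.
 By Proposition~\ref{upper-bound-prop}, we have $\pd_RF\le n$.
 This is a contradiction.
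\end{proof}

\Section{Solvable Groups in Kropholler's Hierarchy}
\label{hierarchy-secn}

 We use the following facts from~\cite{Kro}: the class $\HF$ is closed
under subgroups and under unions of countable ascending chains, and it
contains all finitely generated solvable groups and all finitely
generated linear groups.

 The positive half of the main result rests on a known
construction~\cite{DKLT}.
 We include the proof, as the dimension count will be needed again.

\begin{lem} \label{model-lem}
 For any group $G$ of cardinality at most\/~$\aleph_n$, there is
a contractible $G$-complex of dimension at most $n+1$ in which every
cell stabilizer is contained in a finitely generated subgroup of~$G$.
\end{lem}

\begin{proof}
 For a group $H$, let $\cF(H)$ be the family of all subgroups of its
finitely generated subgroups.
 A \emph{model} for $H$ is an $H$-complex $X$ with the stabilizers in
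$\cF(H)$ such that $X^S$ is contractible for all $S\in\cF(H)$.
 Any $H$-complex with the stabilizers in $\cF(H)$ has a cellular
$H$-map to any model, and any $H$-map between two models is
an $H$-homotopy equivalence~\cite[Section~1]{Luck}.
 We construct a model of dimension at most $n+1$ for $G$ by induction
on~$n$.

 A countable group $G$ is the union of an ascending sequence of finitely
generated subgroups~$G_j$.
 The tree with the set of vertices $\coprod_jG/G_j$, in which $gG_j$ is
joined to $gG_{j+1}$, is a model for~$G$.

 For $n\ge1$, write $G$ as the union of a continuous chain of subgroups
$G_\alpha$, \ $\alpha<\omega_n$, of cardinality at most~$\aleph_{n-1}$.
 Choose models $Y_\alpha$ for $G_\alpha$ of dimension at most~$n$.
 We define an ascending chain of models $X_\alpha$ for $G_\alpha$ of
dimension at most $n+1$.
 Put $X_0=Y_0$, and let $X_{\alpha+1}$ be the double mapping cylinder of
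cellular equivariant maps
$$
 G_{\alpha+1}\times_{G_\alpha}X_\alpha\longleftarrow
 G_{\alpha+1}\times_{G_\alpha}Y_\alpha\rarrow Y_{\alpha+1},
$$
the left one being induced from a $G_\alpha$-map
$Y_\alpha\rarrow X_\alpha$.
 The left map is an equivariant homotopy equivalence, so $X_{\alpha+1}$
is equivariantly homotopy equivalent to $Y_{\alpha+1}$, and is a model.
 At a limit ordinal $\gamma\le\omega_n$ (with $G_{\omega_n}=G$), take
the union.
 It is a model, because every $S\in\cF(G_\gamma)$ belongs to
$\cF(G_\alpha)$ for all large enough $\alpha<\gamma$, and the union of
a chain of contractible subcomplexes is contractible.
\end{proof}

\begin{thm} \label{main-thm}
\textup{(a)} For any regular cardinal $\kappa>\aleph_\omega$, the class
of all groups having no solvable subgroup of cardinality~$\kappa$ is
$\bH$-closed. \par
\textup{(b)} A solvable group belongs to\/ $\HF$ if and only if its
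cardinality is at most\/~$\aleph_\omega$.
\end{thm}

\begin{proof}
 Part~(a): let a group $\Gamma$ with a solvable subgroup $G$ of
cardinality~$\kappa$ act on a contractible complex of dimension~$n$.
 Since $\kappa>\aleph_n$, Theorem~\ref{stabilizer-thm} provides a cell
whose stabilizer in $G$ has cardinality~$\kappa$.
 The stabilizer of this cell in $\Gamma$ does not belong to the class.

 Part~(b): the class from part~(a) with $\kappa=\aleph_{\omega+1}$
contains the finite groups, so it contains $\HF$.
 Any group of cardinality greater than~$\aleph_\omega$ has a subgroup of
cardinality~$\aleph_{\omega+1}$.
 This proves the ``only if'' assertion.

 Conversely, by Lemma~\ref{model-lem}, any group of cardinality less
than~$\aleph_\omega$ in $\LHF$ belongs to $\HF$.
 A group of cardinality~$\aleph_\omega$ is the union of a countable
chain of subgroups of smaller cardinalities.
 So $\HF$ contains all the groups of cardinality at most~$\aleph_\omega$
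from $\LHF$, and in particular the solvable ones.
\end{proof}

\begin{cor} \label{HF-LHF-cor}
 The free abelian group of rank\/~$\aleph_{\omega+1}$ belongs to\/
$\LHF$ but not to\/ $\HF$.
 The least cardinality of a group in\/ $\LHF\setminus\HF$
is\/~$\aleph_{\omega+1}$. \qed
\end{cor}

\Section{Cohomological Dimension of Amenable Groups}
\label{amenable-secn}

 The induction in Proposition~\ref{lower-bound-prop} depends on
splitting off a direct summand by means of a central idempotent.
 Nothing of the kind is available in the group algebra of an arbitrary
locally finite group.
 In this section we factor out $n$~subcomplexes at once, and study
the top homology of the result.

 Let $k$~be a field.
 For a $G$-set $\Omega$, denote by $k[\Omega]$ the permutation module,
and by $\supp v\subset\Omega$ the finite support of its element~$v$.
 A group $G$ is \emph{amenable} if there is a finitely additive
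probability measure~$\mu$ on all the subsets of $G$ which is invariant
under right translations.
 All locally finite groups are amenable.
 The next two lemmas are in the spirit of Tamari's argument deducing
the Ore condition from amenability~\cite{Tam}.

\begin{lem} \label{measure-lem}
 Let $G$ be an amenable group, $K\subset G$ be a subgroup, $\Omega$ be
a $G$-set, and $v\in k[\Omega]$.
 Assume that the stabilizer of every point of\/ $\supp v$ contains $K$ as
a subgroup of infinite index.
 Let $B\subset G$ be a union of left cosets of $K$ such that the family
of vectors $gv$, indexed by $gK\in B/K$, is linearly independent.
 Then $\mu(B)=0$.
\end{lem}

\begin{proof}
 By linear independence, the union of any $r$ members of the family of
finite sets $g\cdot\supp v$, \ $gK\in B/K$, has at least $r$~elements.
 According to M.~Hall's marriage theorem for arbitrary families of finite
sets~\cite{Hall}, there is an injective map $f\colon B/K\rarrow\Omega$
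with $f(gK)\in g\cdot\supp v$.
 So $B$ is the union of the finitely many sets
$$
 B_x=\{\,g\in B\mid f(gK)=gx\,\},\qquad x\in\supp v.
$$
 Let $l$ and~$l'$ belong to the stabilizer of~$x$, and suppose that
$gl=g'l'$ for some $g$, $g'\in B_x$.
 Then $gx=g'x$, hence $gK=g'K$ by the injectivity of~$f$, and it follows
that $Kl=Kl'$.
 Thus $B_x$ has infinitely many pairwise disjoint right translates, so
$\mu(B_x)=0$.
\end{proof}

\begin{lem} \label{kernel-lem}
 Let $G$ be an amenable group and $K\subset G$ be a subgroup. \par
\textup{(a)} If $K$ is a subgroup of infinite index in each of
the subgroups $L_1,\dotsc,L_n\subset G$, then the natural map
$k[G/K]\rarrow\bigoplus_{i=1}^nk[G/L_i]$ is not injective. \par
\textup{(b)} If $K$ is infinite, then\/ $\Hom_{kG}(Z,kG)=0$ for every
submodule $Z\subset k[G/K]$.
\end{lem}

\begin{proof}
 Part~(a): put $\Omega=\coprod_iG/L_i$, and let $v\in k[\Omega]$ be
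the sum of the trivial cosets.
 Our map takes $gK$ to~$gv$.
 If it were injective, Lemma~\ref{measure-lem} would give $\mu(G)=0$.

 Part~(b): suppose that a morphism $Z\rarrow kG$ takes an element~$z$ to
$y\ne0$.
 Choose $B\subset G$ such that the vectors $gy$, \ $g\in B$, form a basis
of the vector space $kGy$.
 Then the vectors $gz$, \ $g\in B$, are linearly independent as well.
 Lemma~\ref{measure-lem}, applied to the trivial subgroup and
the vector~$z$, shows that $\mu(B)=0$.
 On the other hand, every element of $G$ lies in the support of some
translate of~$y$, hence in the support of some basis vector.
 So $G=B\cdot\supp y$ is a finite union of right translates of $B$,
which is impossible.
\end{proof}

 For a group $H$, let $P_\bu(H)$ denote the standard free resolution of
the trivial $kH$-module~$k$.
 So $P_p(H)=k[H^{p+1}]$, the group acts diagonally on the left, and
the differential~$\partial$ is the alternating sum of the maps omitting
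one entry.
 For a subgroup $H\subset G$, let $P^H_\bu\subset P_\bu(G)$ be
the subcomplex spanned by the tuples $(g_0,\dotsc,g_p)$ with
$g_0H=\dotsb=g_pH$.
 Then $P^H_\bu\simeq kG\ot_{kH}P_\bu(H)$ is a resolution of $k[G/H]$.

\begin{lem} \label{cube-lem}
 Let $H_1,\dotsc,H_n$ be subgroups of a group~$G$.
 Put $K=\bigcap_iH_i$ and $L_i=\bigcap_{j\ne i}H_j$, an empty
intersection being~$G$.
 Then $\overline P_\bu=P_\bu(G)/\sum_iP_\bu^{H_i}$ is a complex of free
$kG$-modules, whose homology in degree~$n$ is isomorphic to the kernel of
the natural map $k[G/K]\rarrow\bigoplus_ik[G/L_i]$.
\end{lem}

\begin{proof}
 The terms of $\overline P_\bu$ have bases of tuples which are freely
permuted by~$G$.
 For $J\subset\{1,\dotsc,n\}$, put $H_J=\bigcap_{i\in J}H_i$.
 The alternating sums of the inclusions form a sequence of complexes
$$
 0\rarrow P_\bu^K\rarrow\bigoplus_{|J|=n-1}P_\bu^{H_J}\rarrow\dotsb
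 \rarrow\bigoplus_{|J|=1}P_\bu^{H_J}\rarrow P_\bu(G)\rarrow
 \overline P_\bu\rarrow0.
$$
 It is exact.
 Indeed, in each degree it decomposes into a direct sum indexed by
the tuples~$x$.
 Let $J(x)$ be the set of all~$i$ for which $x$ belongs to
$P_\bu^{H_i}$.
 The summand indexed by~$x$ is an isomorphism $k\rarrow k$ if $J(x)$ is
empty, and the augmented chain complex of the simplex with the vertex
set $J(x)$ otherwise.

 Since $P_\bu^{H_J}$ is a resolution of $k[G/H_J]$, it follows that
$\overline P_\bu$ is quasi-isomorphic to the complex having
$\bigoplus_{|J|=p}k[G/H_J]$ in degree~$p$, for $0\le p\le n$.
 The homology of the latter complex in degree~$n$ is the kernel in
question.
\end{proof}

 The choice of subgroups in the next proof follows the pattern of
Kuratowski's characterization of the alephs by free sets~\cite{Kur}.

\begin{thm} \label{amenable-thm}
 Let $G$ be an amenable group of cardinality at least\/~$\aleph_n$.
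 Then\/ $\cd_kG\ge n+1$ for every field~$k$.
\end{thm}

\begin{proof}
 Suppose that $\cd_kG\le n$.
 By Lemma~\ref{equation-lem}, there is a $kG$-module morphism
$s\colon P_n(G)\rarrow P_{n+1}(G)$ with $\partial s\partial=\partial$.
 Call a subgroup $H\subset G$ \emph{closed} if
$s(P_n(H))\subset P_{n+1}(H)$.
 In this case, $s(P_n^H)\subset P_{n+1}^H$ by equivariance.
 The value of~$s$ on a tuple involves only finitely many elements of $G$,
so any infinite subset of $G$ is contained in a closed subgroup of
the same cardinality.

 By descending recursion on $i=n,\dotsc,1$, we choose closed subgroups
$H_i$ and countable subsets $\Sigma_i\subset G$.
 We keep the condition that $K_i=H_{i+1}\cap\dotsb\cap H_n$ has
cardinality at least~$\aleph_i$, which is true for $K_n=G$.
 Let $H_i$ be a closed subgroup of cardinality~$\aleph_{i-1}$ containing
the sets $\Sigma_{i+1},\dotsc,\Sigma_n$ and some $\aleph_{i-1}$~elements
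of~$K_i$.
 Then $K_{i-1}=H_i\cap K_i$ has cardinality~$\aleph_{i-1}$.
 As $|K_i|>|H_i|$, we can choose a countable subset
$\Sigma_i\subset K_i$ meeting infinitely many left cosets of~$H_i$.

 By construction, $\Sigma_i\subset H_j$ for all $j\ne i$.
 In the notation of Lemma~\ref{cube-lem}, we conclude that the subgroup
$K=K_0$ is infinite and has infinite index in each~$L_i$.
 So the module $Z=\ker(k[G/K]\to\bigoplus_ik[G/L_i])$ is nonzero by
Lemma~\ref{kernel-lem}(a).

 Since the subgroups $H_i$ are closed, $s$~descends to the complex
$\overline P_\bu$.
 By Lemma~\ref{equation-lem}, the cokernel of
$\overline P_{n+1}\rarrow\overline P_n$ is projective.
 By Lemma~\ref{cube-lem}, this cokernel has a submodule isomorphic
to~$Z$.
 So $Z$ embeds into a free $kG$-module, contrary to
Lemma~\ref{kernel-lem}(b).
\end{proof}

 Part~(a) of the following corollary includes Holt's conjecture~(i).

\begin{cor} \label{Holt-cor}
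 Let $G$ be a locally finite group of cardinality\/~$\aleph_n$.  Then
\par
\textup{(a)} $\cd_kG=n+1$ for any field~$k$ whose characteristic is not
the order of an element of~$G$; \par
\textup{(b)} the least dimension of a contractible $G$-complex with
finite stabilizers is $n+1$.
\end{cor}

\begin{proof}
 For a field~$k$ as in~(a), and in particular for $k=\boQ$, the chain
complex of a contractible $G$-complex with finite stabilizers is
a projective resolution of the $kG$-module~$k$.
 So the dimension of such a $G$-complex is at least $\cd_kG$.
 We have $\cd_kG\ge n+1$ by Theorem~\ref{amenable-thm}, and
Lemma~\ref{model-lem} provides such a $G$-complex of dimension at most
$n+1$.
\end{proof}

\Section{Top Cohomology of Locally Finite Groups}
\label{top-secn}

 In this section we deduce Holt's conjecture~(ii) from~(i).
 The argument uses the stationary set measuring nonprojectivity of
a module, as in Eklof's theory of the $\Gamma$-invariant~\cite{EM}.
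 No prediction principle is needed, because $kG$ is a free module of
large rank over any smaller subgroup.

\begin{thm} \label{top-thm}
 Let $G$ be a locally finite group of cardinality\/~$\aleph_n$, and let
$k$~be a field whose characteristic is not the order of an element
of~$G$.
 Then $H^{n+1}(G,kG)$ has cardinality\/~$|k|^{\aleph_n}$.
\end{thm}

\begin{proof}
 Put $\kappa=\aleph_n$.
 There are at most $|k|^\kappa$ cochains, so it suffices to embed
the vector space $k^\kappa$ into $H^{n+1}(G,kG)$.

 The case $n=0$ is classical.
 Write $G$ as the union of a strictly ascending sequence of finite
subgroups~$G_j$.
 If a function $f\colon G\rarrow k$ vanishes on $G_0$ and is constant on
each of the sets $G_{j+1}\setminus G_j$, then $g\longmapsto gf-f$ is
a derivation with values in~$kG$.
 It is inner only if $f$ is constant outside of a finite set.
 So $H^1(G,kG)$ contains the quotient of $k^\omega$ by the eventually
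constant sequences.
 This quotient contains a copy of $k^\omega$: partition $\omega$ into
infinitely many infinite sets, and take the sequences which are constant
on each of them and vanish on the first one.

 Now let $n\ge1$.
 For a subgroup $H\subset G$, a $p$-cochain of $H$ will mean
a $kH$-module morphism $P_p(H)\rarrow kG$.
 Put $W(H)=\partial P_n(H)\subset P_{n-1}(H)$.
 Then the $n$-cocycles of $H$ are identified with the $kH$-module
morphisms $W(H)\rarrow kG$.
 For $H\subset H'$, the submodule $kH'\cdot W(H)\subset W(H')$ is
isomorphic to $kH'\ot_{kH}W(H)$.
 By Corollary~\ref{Holt-cor}(a), the $kH$-module $W(H)$ is projective
when $\aleph_0\le|H|<\kappa$, while the $kG$-module $W(G)$ is not.

 \emph{A stationary set.}
 Write $G$ as the union of a continuous chain of infinite subgroups
$G_\alpha$, \ $\alpha<\kappa$, of cardinality less than~$\kappa$.
 The projective modules $W_\alpha=kG\cdot W(G_\alpha)$ form a continuous
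chain with the union $W(G)$.
 Let $E$ be the set of all~$\alpha$ for which there is $\beta>\alpha$
such that $W_\alpha$ is not a direct summand of~$W_\beta$.
 If $E$ were disjoint from a club, then the subchain indexed by this club
would exhibit $W(G)$ as a direct sum of projective modules.
 So $E$ is stationary.
 If $\beta$~has the above property for~$\alpha$, then so do all larger
ordinals.
 Restricting the chain to a sufficiently sparse club and renumbering it,
we may therefore assume that $W_\alpha$ is not a direct summand of
$W_{\alpha+1}$ for all~$\alpha$ in a stationary set~$E$.

 \emph{Nonextendable cocycles.}
 Let $\alpha\in E$.
 The projective $kG_{\alpha+1}$-module
$U_\alpha=kG_{\alpha+1}\cdot W(G_\alpha)$ is not a direct summand of
$W(G_{\alpha+1})$, since a splitting could be induced up to~$G$.
 We have a decomposition of $kG_{\alpha+1}$-modules
$kG=kG_{\alpha+1}\oplus N_\alpha$, where
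$N_\alpha=k[G\setminus G_{\alpha+1}]$ is free of rank~$\kappa$.
 As $U_\alpha$ has less than~$\kappa$ generators, there is a split
monomorphism $U_\alpha\rarrow N_\alpha$.
 Its restriction to $W(G_\alpha)$ is an $N_\alpha$-valued
$n$-cocycle~$\phi_\alpha$ of~$G_\alpha$.
 This cocycle cannot be extended to an $N_\alpha$-valued $n$-cocycle of
$G_{\alpha+1}$, because an extension would give a retraction
$W(G_{\alpha+1})\rarrow N_\alpha\rarrow U_\alpha$.
 For $\alpha\notin E$, put $\phi_\alpha=0$.

 \emph{Construction of cohomology classes.}
 Using Lemma~\ref{equation-lem}, choose $kG_\alpha$-module morphisms
$s_\alpha\colon P_n(G_\alpha)\rarrow P_{n+1}(G_\alpha)$ with
$\partial s_\alpha\partial=\partial$.
 The image of the endomorphism $1-s_\alpha\partial$ of
$P_{n+1}(G_\alpha)$ consists of cycles, hence of boundaries.
 So $c=cs_\alpha\partial$ for every $(n+1)$-cocycle~$c$ of~$G_\alpha$.

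 Given $x=(x_\alpha)\in k^\kappa$, define $(n+1)$-cocycles $c_\alpha$ of
$G_\alpha$, each extending the previous ones, as follows.
 Put $c_0=0$, and take unions at limit ordinals.
 Let $b_\alpha$ be the $n$-cochain of $G_{\alpha+1}$ which extends
$c_\alpha s_\alpha+x_\alpha\phi_\alpha$ and vanishes on the tuples not
contained in a single left coset of~$G_\alpha$.
 Put $c_{\alpha+1}=b_\alpha\partial$.
 Its restriction to $G_\alpha$ is $c_\alpha s_\alpha\partial=c_\alpha$,
as required.
 The union of all the~$c_\alpha$ is an $(n+1)$-cocycle $c(x)$ of $G$,
depending linearly on~$x$.

 \emph{Nontriviality.}
 Suppose that $c(x)=b\partial$ for an $n$-cochain~$b$ of~$G$.
 The ordinals~$\alpha$ for which $b(P_n(G_\alpha))\subset kG_\alpha$ form
a club.
 Let $\alpha\in E$ belong to it.
 Then the cochains $c_\alpha$ and $c_\alpha s_\alpha$ take values in
$kG_\alpha$.
 The difference of $b_\alpha$ and the restriction of~$b$ to
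$G_{\alpha+1}$ is an $n$-cocycle.
 Composing it with the projection $kG\rarrow N_\alpha$, we obtain
an $N_\alpha$-valued $n$-cocycle of $G_{\alpha+1}$ extending
$x_\alpha\phi_\alpha$.
 Hence $x_\alpha=0$.

 Thus $c(x)$ is not a coboundary if $x_\alpha\ne0$ for stationarily many
$\alpha\in E$.
 By Solovay's theorem~\cite[Theorem~8.10]{Jech}, the set $E$ is
a disjoint union of $\kappa$~stationary sets.
 The functions~$x$ which are constant on each of these and vanish outside
of $E$ form a vector space isomorphic to $k^\kappa$, and it maps
injectively to $H^{n+1}(G,kG)$.
\end{proof}

\Section{Examples and Counterexamples}
\label{examples-secn}

 We begin with some consequences for particular groups.

\begin{exs}
 (1)~Let $k$~be a field and $d\ge1$.
 Then $\mathrm{GL}_d(k)$ belongs to $\HF$ if and only if
$|k|\le\aleph_\omega$.
 Indeed, this group contains the abelian group~$k^*$, and it lies in
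$\LHF$; so Theorem~\ref{main-thm}(b) and Corollary~\ref{HF-LHF-cor}
apply.

\smallskip

 (2)~By K\"onig's theorem, $2^{\aleph_0}\ne\aleph_\omega$.
 So each of the abstract groups $\mathbb R$ and $\mathrm{GL}_d(\boC)$
belongs to $\HF$ if and only if $2^{\aleph_0}<\aleph_\omega$.
 In particular, whether they are hierarchically decomposable is
independent of ZFC.

\smallskip

 (3)~The direct sum of $\aleph_{\omega+1}$ copies of $\boZ/2$ is
a locally finite group outside of~$\HF$.
 It is the base group of the restricted wreath product of $\boZ/2$ with
the free group of rank~$\aleph_{\omega+1}$.
 Both the factors belong to $\bH_1\mathfrak F$.
 So $\HF$ is closed neither under directed unions nor under restricted
wreath products.

\smallskip

 (4)~Any group in $\bH_1\mathfrak F$ has finite cohomological dimension
over~$\boQ$.
 By Theorem~\ref{amenable-thm}, the amenable groups in
$\bH_1\mathfrak F$ have cardinality less than~$\aleph_\omega$.
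 In view of Lemma~\ref{model-lem}, a locally finite group belongs to
$\bH_1\mathfrak F$ if and only if its cardinality is less
than~$\aleph_\omega$.
\end{exs}

 The remaining examples show what happens when our assumptions are
relaxed.

\begin{exs}
 (1)~By Lemma~\ref{model-lem}, any group of cardinality~$\aleph_n$ acts
on a contractible complex of dimension at most $n+1$ with countable
stabilizers.
 So the bound on the dimension in Theorem~\ref{stabilizer-thm} is
the best possible for every $n\ge1$.

\smallskip

 (2)~A group of cardinality~$\aleph_\omega$ is the union of an ascending
sequence of smaller subgroups, so it acts on a tree with all
the stabilizers of cardinality less than~$\aleph_\omega$.
 Thus the regularity of~$\kappa$ is needed in
Theorem~\ref{stabilizer-thm}.

\smallskip

 (3)~A free group of any rank acts freely on a tree.
 So Theorems~\ref{stabilizer-thm}, \ref{main-thm}(b),
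and~\ref{amenable-thm} all fail for arbitrary groups.
\end{exs}

\bigskip
\end{document}
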